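\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{maincor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\IC}{\mathrm{IC}}
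\newcommand{\IH}{\mathit{IH}}
\newcommand{\IP}{\mathit{IP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\nn}[1]{\|#1\|^2}

\title{Intersection cohomology of moduli of sheaves on nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the intersection cohomology of the moduli space of semistable torsion-free sheaves on an irreducible curve with $\delta$ nodes, in every rank and degree. It is the $\SL_2^\delta$-invariant part of the intersection cohomology of the moduli space of bundles on a smooth curve of the same genus. The other isotypic components are the intersection cohomology groups of the strata of sheaves which are not locally free. This gives closed formulas for the intersection Betti numbers. We also prove that the direct image of the intersection complex of the relative moduli space has full support in a versal family of irreducible nodal curves. For such families, this extends the support theorem of Maulik--Yun and Migliorini--Shende from rank one to arbitrary rank.
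\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible complex projective curve of arithmetic genus $g \geq 2$, with nodes $x_1, \ldots, x_\delta$ and no other singularities. Its normalization has genus $h = g - \delta$. For $r \geq 1$ and $d \in \ZZ$, let
\[ U_X(r,d) \]
be the moduli space of semistable torsion-free sheaves $F$ on $X$ of rank $r$ and degree $d = \chi(F) - r(1-g)$ \cite{Ses82}. It is an irreducible projective variety of dimension $D = (g-1)r^2 + 1$. It is the limit of the moduli spaces $U_C(r,d)$ of vector bundles as a smooth curve $C$ of genus $g$ degenerates to $X$, and for $\delta>0$ it is singular even when $r$ and $d$ are coprime. The intersection Betti numbers of $U_C(r,d)$ are known for all $r$ and $d$. On nodal curves, the calculations we know of stop at rank two. Our aim is to compute the intersection cohomology of $U_X(r,d)$ in general, and to describe the decomposition theorem for the degeneration.

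We say that $F$ has \emph{type} $c = (c_1, \ldots, c_\delta)$ if $F_{x_e} \cong \cO_{x_e}^{\,r - c_e} \oplus \mathfrak{m}_{x_e}^{\oplus c_e}$ for each $e$. For $c \in \ZZ_{\geq 0}^\delta$, write
\[ U_X^c(r,d) \subset U_X(r,d) \]
for the closure of the locus of stable sheaves of type $c$. It is either empty or irreducible of codimension $\nn{c} := \sum_e c_e^2$, and $U_X^0(r,d) = U_X(r,d)$.

On the smooth side, the action of the mapping class group on $\IH^*(U_C(r,d))$ comes from an algebraic representation of $\Sp(H^1(C,\QQ)) = \Sp_{2g}$ (Lemma \ref{lem:Sp}). We restrict it to the block diagonal subgroup $\SL_2^\delta \subset \Sp_{2g}$, whose irreducible representations are
\[ V_c := \Sym^{c_1}(\QQ^2) \boxtimes \cdots \boxtimes \Sym^{c_\delta}(\QQ^2). \]

\begin{mainthm}{1}\label{thm:main}
For all $r$, $d$, $c$ and $j$,
\[ \IH^j(U_X^c(r,d)) \cong \Hom_{\SL_2^\delta}\big(V_c,\ \IH^{j + \nn{c}}(U_C(r,d))\big). \]
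In particular, $\IH^*(U_X(r,d)) \cong \IH^*(U_C(r,d))^{\SL_2^\delta}$.
\end{mainthm}

To turn this into a formula, we introduce a variable $y_e$ for each node and put
\begin{equation}\label{eqn:Ar}
\sA_r := \frac{\prod_{j=1}^r \Big( (1+z^{2j-1})^{2h} \prod_{e=1}^\delta (1 + y_e z^{2j-1})(1 + y_e^{-1}z^{2j-1}) \Big)}{(1-z^{2r})\prod_{j=1}^{r-1}(1-z^{2j})^2}.
\end{equation}
With $\langle x \rangle := 1 + \lfloor x \rfloor - x$, let
\begin{equation}\label{eqn:Ard}
\sA_{r,d} := \sum_{r_1 + \cdots + r_s = r} (-1)^{s-1} z^{2(g-1)\sum_{i<j} r_ir_j} \prod_{i=1}^{s-1} \frac{z^{2(r_i + r_{i+1})\langle (r_1 + \cdots + r_i)d/r\rangle}}{1 - z^{2(r_i + r_{i+1})}} \prod_{i=1}^s \sA_{r_i},
\end{equation}
where the sum runs over compositions of $r$. Finally, define $\sI_{r,d}$ by requiring, for each $\mu \in \QQ$, that
\begin{equation}\label{eqn:Ird}
1 + \sum_{d/r = \mu} z^{(1-g)r^2}\sA_{r,d}\,T^r = \Exp\Big( \sum_{d/r=\mu} z^{(1-g)r^2}\frac{\sI_{r,d}}{1-z^2}\,T^r \Big).
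\end{equation}
Here $\Exp$ is the plethystic exponential whose Adams operations raise $-z$, the $y_e$ and $T$ to the $n$th power. If $\gcd(r,d) = 1$, then simply $\sI_{r,d} = (1-z^2)\sA_{r,d}$. We write $\IP(Y) = \sum_j \dim \IH^j(Y)z^j$.

\begin{maincor}{2}\label{cor:formula}
The polynomial $z^{\nn{c}}\IP(U_X^c(r,d))$ is the coefficient of $y_1^{c_1}\cdots y_\delta^{c_\delta}$ in
\[ \sI_{r,d}\cdot\prod_{e=1}^\delta (1 - y_e^{-2}). \]
\end{maincor}

Some values are listed in Table \ref{table:values}.

Next we let the curve move. Let $\cX \to B$ be a flat projective family of irreducible curves of arithmetic genus $g\geq 2$ with at worst nodes, over a smooth connected variety. We call the family \emph{versal} if, at every $b \in B$, the functions $t_1, \ldots, t_\delta$ in the local equations $xy = t_e$ of the nodes of $\cX_b$ are part of a system of coordinates on $B$. Any \'etale chart of the locus of irreducible curves in $\overline{\mathcal{M}}_g$ is an example. Let
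\[ \pi : M \to B \]
be the relative moduli space, with fibers $U_{\cX_b}(r,d)$ \cite{Sim94}; over $\overline{\mathcal{M}}_g$ this is the compactification of Pandharipande \cite{Pan96}. Over the locus $B^\circ$ of smooth curves, the groups $\IH^j(U_{\cX_b}(r,d))$ form a local system $L^j$.

\begin{mainthm}{3}\label{thm:support}
For a versal family, and for all $r$ and $d$,
\[ R\pi_*\IC_M \cong \bigoplus_j \IC_B(L^j)[D - j]. \]
That is, no summand in the decomposition theorem is supported on the locus of singular curves.
\end{mainthm}

The formulas are short in small rank. Here is the first case beyond Jacobians.

\begin{maincor}{4}\label{cor:ranktwo}
For odd $d$,
\[ \IP(U_X(2,d)) = \frac{(1+z)^{2h}(1+z^3)^{2h}(1+z^2+z^4+z^6+z^8)^\delta - z^{2g}(1+z)^{4h}(1+3z^2+z^4)^\delta}{(1-z^2)(1-z^4)}. \]
\end{maincor}

\subsection{Remarks on the results}
At $y_1 = \cdots = y_\delta = 1$, the series $\sA_r$ is the Atiyah--Bott series of the stack of bundles on a smooth curve of genus $g$. So Corollary \ref{cor:formula} is a substitution rule. For each node, one replaces a factor $(1+z^{2j-1})^2$ by $(1+yz^{2j-1})(1+y^{-1}z^{2j-1})$, and then integrates over $\mathrm{SU}(2)$. The power of $y$ has a modular meaning: it records the dimension of the gluing datum at the node.

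When $r = 1$, the normalization of $U_X(1,d)$ is a $(\PP^1)^\delta$-bundle over an abelian variety of dimension $h$. Its Poincar\'e polynomial $(1+z)^{2h}(1+z^2)^\delta$ is visibly that of the invariants in $\bigwedge^* H^1(C)$.

In rank one, the support theorem also holds for reducible curves \cite{MSV21}. In higher rank, irreducibility is necessary. If a smooth curve degenerates to two smooth curves meeting at a point, then the moduli space in rank two and odd degree degenerates to a union of two components inside a smooth total space \cite{NS97}. The top cohomology of the special fiber then has rank two, while the summands of full support contribute rank one. We do not know whether Theorem \ref{thm:support} holds for integral curves with arbitrary planar singularities.

\subsection{Techniques}
We replace $M$ by a fine moduli space $P \to M$ which is generically a projective bundle, and study the nearby cycles $\Psi$ on its special fiber. A local calculation shows that the composition factors of $\Psi$ are the intersection complexes of the strata, with the stratum of type $c$ occurring $\dim V_c$ times. The same sum of intersection complexes is the direct image of the constant sheaf from a family of smooth projective varieties $G_k$, $k \in \ZZ^\delta$. These parametrize bundles on the normalization together with a subspace of dimension $r + k_e$ in the sum of the two fibers over $x_e$.

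We count all the $G_k$ at once. After weighting $G_k$ by $y^kz^{\nn{k}}$, the Harder--Narasimhan recursion becomes the recursion for a smooth curve of genus $g$, and the finite Jacobi triple product identity matches the initial terms. Hence the composition factors of $\Psi$ have exactly as much cohomology as the general fiber. This forces hypercohomology to be exact on all subquotients of $\Psi$, and both theorems follow. A dimension estimate takes us from $P$ back to $M$.

\subsection{Related work}
The Betti numbers of $U_C(r,d)$ in the coprime case are due to Harder--Narasimhan, Desale--Ramanan and Atiyah--Bott \cite{AB83}, and Zagier \cite{Zag96} put them in closed form. In the remaining cases, the intersection Betti numbers were found by Kirwan \cite{Kir86} for $r=2$ and by Mozgovoy--Reineke \cite{MR15} in general; see also \cite{FST25}.

The use of nodal degenerations to study these spaces goes back to Gieseker \cite{Gie84}. For rank two, fixed determinant and one node, Basu--Dan--Kaur \cite{BDK18} computed limit mixed Hodge structures, and Dan--Kaur \cite{DK19} computed the Hodge--Poincar\'e polynomials of the special fibers. Recently Das \cite{Das26} computed the intersection Poincar\'e polynomial of Gieseker's model, again in rank two, degree one and with one node. Rank two sheaves on curves with two components are treated in \cite{BDS17, HLY25}.

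For $r = 1$, Theorem \ref{thm:support} is due to Maulik--Yun \cite{MY14} and Migliorini--Shende \cite{MS13}, who allow all planar singularities. It was extended to reducible curves in \cite{MSV21} and to degenerate stability conditions by Wu \cite{Wu26}. These results concern rank one only, where the Jacobian acts with a dense orbit on each component.

Several of our tools come from earlier work. The idea of excluding extra summands by a count at nodal curves is from \cite{MS13}. Generalized parabolic bundles are due to Bhosle \cite{Bho92}; see also \cite{NR93}. The space $P$ and the estimate in Lemma \ref{lem:small} adapt the framed moduli spaces and the virtual smallness argument of \cite{MeR19, MR15}. The matrix equation of \S\ref{sec:matrix} also occurs in local models of Shimura varieties, where composition factors of nearby cycles were studied by G\"ortz--Haines \cite{GH07}.

\section{Nearby cycles and primitive parts}

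All sheaves have rational coefficients, and direct images are derived. The complexes $\IC$ and the nearby cycle functors $\psi_t$ are normalized to be perverse. We use the decomposition theorem \cite{BBD} freely.

\subsection{Primitive parts}
Let $A$ be an object of an abelian category, with commuting nilpotent endomorphisms $N_1, \ldots, N_\delta$. For $c \in \ZZ^\delta_{\geq 0}$ put $N^c = \prod_e N_e^{c_e}$, and define
\[ K_c(A) := \im N^c \cap \bigcap_e \ker N_e, \qquad \Pi_c(A) := K_c(A) \Big/ \sum_e K_{c + \varepsilon_e}(A), \]
where the $\varepsilon_e$ are the standard basis vectors. Suppose that $H$ is a representation of $\SL_2^\delta$ and that $N_e$ is a nonzero nilpotent element of the $e$th copy of $\mathfrak{sl}_2$. Then
\begin{equation}\label{eqn:PiHom}
\Pi_c(H) \cong \Hom_{\SL_2^\delta}(V_c, H).
\end{equation}

\begin{lem}\label{lem:filtration}
Let $A$ be a perverse sheaf which is locally an external product $A_1 \boxtimes \cdots \boxtimes A_\delta \boxtimes \QQ_{\CC^n}[n]$, with $N_e$ acting on $A_e$. Then $\Pi_c(A)$ is locally $\Pi_{c_1}(A_1) \boxtimes \cdots \boxtimes \Pi_{c_\delta}(A_\delta) \boxtimes \QQ_{\CC^n}[n]$. Moreover, $A$ has a finite filtration whose quotients are the $\Pi_c(A)$, each occurring $\dim V_c$ times.
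\end{lem}

\begin{proof}
The first claim holds because $\boxtimes$ is exact in each variable. For the second, put $A_{\leq m} = \bigcap_e \ker N_e^{m_e+1}$. Refining the partial order on the indices $m$ to a total order, we get a filtration of $A$ with quotients $A_{\leq m}/\sum_e A_{\leq m - \varepsilon_e}$, and $N^m$ maps this quotient isomorphically to $K_m(A)$. In the same way, $K_m(A)$ has a filtration with quotients $\Pi_c(A)$ for $c \geq m$. Each of these statements says that a globally defined map is an isomorphism. So it can be checked locally, where it reduces to the evident case $\delta = 1$. There are $\prod_e(c_e+1) = \dim V_c$ indices $m \leq c$.
\end{proof}

\subsection{Tight complexes}
For a constructible complex $A$ on a projective variety $Y$, let
\[ \tau(A) := \sum_Q \dim H^*(Y, Q), \]
where $Q$ runs over the composition factors of all the perverse cohomology sheaves of $A$, with multiplicity. Then $\dim H^*(Y,A) \leq \tau(A)$, and we call $A$ \emph{tight} if equality holds. Sums of shifts of simple perverse sheaves are tight. The function $\tau$ is subadditive in distinguished triangles, and additive in direct sums and in short exact sequences of perverse sheaves. In particular, a direct summand of a tight complex is tight.

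\begin{lem}\label{lem:tight}
Let $A$ be a tight perverse sheaf on $Y$.
\begin{enumerate}
\item If $A$ carries commuting nilpotent endomorphisms $N_e$, then $H^j(Y, K_c(A)) = K_c(H^j(Y,A))$ and $H^j(Y,\Pi_c(A)) = \Pi_c(H^j(Y,A))$.
\item If the composition factors of $A$ are intersection complexes of subvarieties with constant coefficients, then $f_*A$ is tight for any morphism $f$ to a projective variety.
\end{enumerate}
\end{lem}

\begin{proof}
Given an exact sequence $0 \to A' \to A \to A'' \to 0$, we have
\[ \dim H^*(A) \leq \dim H^*(A') + \dim H^*(A'') \leq \tau(A') + \tau(A'') = \tau(A). \]
So $A'$ and $A''$ are tight and all connecting maps vanish. Thus tight perverse sheaves form an abelian subcategory on which each $H^j$ is exact, which gives (1). In (2), each $f_*Q$ is tight by the decomposition theorem. Hence $\tau(f_*A) \leq \sum_Q \tau(f_*Q) = \tau(A) = \dim H^*(f_*A)$.
\end{proof}

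\subsection{A matrix equation}\label{sec:matrix}
For $a \geq 0$, let
\[ Z_a := \{ (\alpha, \beta, t) \in \mathrm{Mat}_a \times \mathrm{Mat}_a \times \CC \mid \alpha\beta = \beta\alpha = t \cdot 1 \}. \]
The open subset $t \neq 0$ is isomorphic to $\GL_a \times \Gm$. The group $\GL_a \times \GL_a$ acts on $Z_a$ and preserves $t$. Its orbits in the fiber $t = 0$ are the sets $O_{i,j}$, $i + j \leq a$, on which $\alpha$ and $\beta$ have ranks $i$ and $j$. They all lie in the closure of $t \neq 0$, and their stabilizers are connected.

We call $c = a - i - j$ the \emph{corank} of $O_{i,j}$, and write $Z_a^c$ for the closure of the union of the orbits of corank $c$. By row and column operations, the pair $(Z_a,t)$ near a point of corank $c$ is the product of $(Z_c,t)$ near the origin with a smooth germ. In particular $\dim O_{i,j} = a^2 - c^2$. We will twice use the identity
\begin{equation}\label{eqn:grass}
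2\dim\big(\Gr(m,c) \times \Gr(n,c)\big) = c^2 - k^2 - (m-n)^2, \qquad k = c - m - n.
\end{equation}

\begin{prop}\label{prop:local}
Let $\Psi_a = \psi_t\IC_{Z_a}$.
\begin{enumerate}
\item The stalk of $\Psi_a$ at a point of corank $c$ is $H^*(\GL_c)[a^2]$. The monodromy of $\Psi_a$ is unipotent; we write $N$ for its logarithm.
\item We have $\Pi_c(\Psi_a) \cong \IC_{Z_a^c}$ for all $c$, where $Z_a^c$ is empty for $c>a$.
\item The natural map $\IC_{Z_a}|_{t=0}[-1] \to \Psi_a$ is an isomorphism onto $\ker N$.
\end{enumerate}
\end{prop}

\begin{proof}
Scaling $\alpha$ and $\beta$ contracts $Z_c$ to the origin, and $t$ is homogeneous of degree two. So the Milnor fiber at the origin is homotopy equivalent to $\{t = 1\} \cong \GL_c$. The monodromy is multiplication by $-1$, which is homotopic to the identity. This proves (1). Part (3) holds for any intermediate extension across $t=0$, since the canonical map is then surjective and the variation map is injective.

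For (2), we first find the composition factors of $\Psi_a$. By equivariance they are among the $\IC_{\overline{O}_{i,j}}$, so their multiplicities are determined by the Euler characteristics of the stalks. By (1), this Euler characteristic is $(-1)^a$ in corank zero and $0$ elsewhere.

For $0 \leq i,j \leq a$, let $R_{i,j}$ be the variety of tuples $(E', E'', \alpha, \beta)$, where $E', E'' \subset \CC^a$ have dimensions $j$ and $i$, and
\[ \im \alpha \subset E'' \subset \ker\beta, \qquad \im\beta \subset E' \subset \ker\alpha. \]
It is a vector bundle over a product of Grassmannians, of total dimension $a^2 - (a-i-j)^2$. The fiber of the projective map $\mu_{i,j} : R_{i,j} \to Z_a$ over a point of $O_{i',j'}$ of corank $c$ is $\Gr(i-i',c) \times \Gr(j-j',c)$. By \eqref{eqn:grass}, $\mu_{i,j}$ is semismall, and $O_{i',j'}$ is relevant exactly when $0 \leq i - i' = j - j' \leq c$. Therefore
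\[ \bigoplus_{i,j} (\mu_{i,j})_*\QQ[\dim R_{i,j}] \cong \bigoplus_{i',j'} \IC_{\overline{O}_{i',j'}}^{\oplus (a - i' - j' + 1)}. \]
As $\dim R_{i,j} \equiv i+j \pmod 2$, the Euler characteristic of the left side at a point of $O_{i',j'}$ is
\[ (-1)^{i'+j'}\sum_{m,n}(-1)^{m+n}\binom{c}{m}\binom{c}{n}, \]
which is $(-1)^a$ for $c = 0$ and $0$ otherwise. We conclude that each orbit of corank $c$ occurs in $\Psi_a$ with multiplicity $c+1$.

To determine $N$, view $\Psi_a$ as a mixed Hodge module. Its weight filtration is the monodromy filtration centered at $a^2$, and the graded pieces are semisimple \cite{Sai90}. Let $\iota$ be the inclusion of the origin, and $u$ that of the locus $t \neq 0$. The cone of $N : \Psi_a \to \Psi_a(-1)$ is $u_*\QQ[a^2+1]$ restricted to $t=0$. Using the contraction once more, we get
\[ H^0(\iota^*\Psi_a)(-1) \cong H^{a^2+1}(\GL_a \times \Gm). \]
The right side has weight $a(a+1) + 2$. So the quotient $\iota_*H^0(\iota^*\Psi_a)$ of $\Psi_a$ is a skyscraper sheaf of weight $a^2 + a$. It follows that the skyscraper occurs in $\im N^a$, and hence in $\Pi_m(\Psi_a)$ for some $m \geq a$. An occurrence in $\Pi_m$ contributes $m+1$ to its multiplicity in $\Psi_a$, and that multiplicity is $a+1$. So it occurs once in $\Pi_a(\Psi_a)$ and in no other $\Pi_m(\Psi_a)$.

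Applying this to the transversal slices, we see that each orbit of corank $c$ occurs once in $\Pi_c(\Psi_a)$ and in no other primitive part. Finally, $\Pi_c(\Psi_a)$ embeds in $\gr^W_{a^2-c}\Psi_a$ \cite[\S1.6]{Del80}, so it is semisimple.
\end{proof}

\section{Framed sheaves and generalized parabolic bundles}

\subsection{Framed sheaves}
Let $\cX \to B$ be a versal family. Our statements are \'etale local on $B$, so we assume that there is a section $\sigma$ through the smooth locus. A \emph{framed sheaf} is a pair $(F, \ell)$, with $F$ a semistable sheaf of rank $r$ and degree $d$ on a fiber and $\ell \subset F_\sigma$ a line, such that $\ell \not\subset F'_\sigma$ for every proper subsheaf $F' \subset F$ of the same slope.

\begin{lem}\label{lem:framed}
Framed sheaves have a moduli space $P$, with a projective morphism $\rho : P \to M$ which is a $\PP^{r-1}$-fibration over the stable locus. The stack of framed sheaves is $P \times B\Gm$.
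\end{lem}

\begin{proof}
Write $M$ as the good quotient of an open subset $R$ of a Quot scheme by a projective linear group \cite{Sim94}, and let $\mathcal{F}$ be the universal sheaf. The line bundle $\cO(r) \otimes \det\mathcal{F}_\sigma$ on the bundle of lines $\PP(\mathcal{F}_\sigma) \to R$ is linearized, and is ample relative to $M$. Let $P$ be the corresponding GIT quotient over $M$.

One-parameter subgroups which have a limit in $R$ correspond to weighted filtrations of $F$ by subsheaves $F'$ of the same slope. The Hilbert--Mumford weight is a positive linear combination of the numbers $\operatorname{rk}F' - r\dim(\ell \cap F'_\sigma)$. Thus the semistable points are stable, and they are exactly the framed sheaves.

If an endomorphism of $F$ acts on $\ell$ by $\lambda$, then the kernel of its difference with $\lambda$ is a subsheaf of the same slope whose fiber contains $\ell$. So the only automorphisms of $(F,\ell)$ are scalars. They act on $\ell$ with weight one, which trivializes the gerbe.
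\end{proof}

We need the deformation theory of torsion-free sheaves at a node, in the form due to Faltings \cite[\S3]{Fal96}; see also \cite{Ses00}. The versal deformation of the module $\mathfrak{m}^{\oplus a}$ over the family $xy = t$ has base $Z_a$, and is the cokernel of $\left(\begin{smallmatrix} x & \alpha \\ \beta & y\end{smallmatrix}\right)$. Free summands do not affect the base. On a curve, deformations of a sheaf are smooth over the product of the local deformations at the nodes. This gives the following statement.

\begin{prop}[Faltings]\label{prop:faltings}
Near a sheaf of type $a$ on $\cX_b$, the space $P$ is analytically isomorphic to a neighborhood of the origin in
\[ Z_{a_1} \times \cdots \times Z_{a_\delta} \times \CC^n. \]
The function $t_e$ is the function $t$ on the $e$th factor, and the remaining coordinates on $B$ are among the coordinates on $\CC^n$. At the $e$th node, the universal sheaf is pulled back from $Z_{a_e}$. In particular, the type of a nearby sheaf on $\cX_b$ is the tuple of coranks. The same holds for smooth charts of the stack of all torsion-free sheaves.
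\end{prop}

In particular $P$ and $M$ are irreducible, since the parts over $B^\circ$ are irreducible and dense. Stable bundles are dense in $M$ because $g \geq 2$. Applying the decomposition theorem to $\rho$, we find that
\begin{equation}\label{eqn:summand}
\IC_M[1-r] \text{ is a direct summand of } \rho_*\IC_P.
\end{equation}
Over $B^\circ$, the map $P \to B$ is smooth and projective. The map $M \to B$ is topologically locally trivial there, by the Narasimhan--Seshadri theorem. We write $P_C$ for the fiber of $P$ over a smooth curve $C$.

\begin{lem}\label{lem:Sp}
The monodromy action of the mapping class group on $\IH^j(U_C(r,d))$ is the restriction of a unique algebraic representation of $\Sp(H^1(C,\QQ))$. As a variation of Hodge structure, $\IH^j(U_C(r,d))$ is a subquotient of a sum of Tate twists of tensor powers of $H^1(C)$.
\end{lem}

\begin{proof}
The stack of all pairs $(F,\ell)$ on $C$ is a projective bundle over the stack of vector bundles. By \cite{AB83}, its cohomology is generated by $c_1(\ell)$ and the K\"unneth components of the Chern classes of the universal bundle. This stack is smooth, and its open substack $P_C \times B\Gm$ has pure cohomology, so the restriction map is surjective. Hence $H^j(P_C)$ is a quotient of a sum of Tate twists of tensor powers of $H^1(C)$, naturally in the pointed curve. By \eqref{eqn:summand}, $\IH^j(U_C(r,d))$ is a summand of $H^j(P_C)$. The mapping class group has Zariski dense image in the symplectic group, so its subquotients are algebraic.
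\end{proof}

\subsection{Generalized parabolic bundles}
Now fix a fiber $X = \cX_b$ with $\delta$ nodes. Let $P_X$ be the fiber of $P$, let $P^{[c]} \subset P_X$ be the locus of type $c$, and let $P^c$ be its closure. Let $\nu : \widetilde{X} \to X$ be the normalization, with $\nu^{-1}(x_e) = \{p_e, q_e\}$.

For $k \in \ZZ^\delta$, a \emph{generalized parabolic bundle} of class $(r,d,k)$ is a vector bundle $E$ on $\widetilde{X}$ of rank $r$ and degree $d - \sum_e k_e$, together with subspaces
\[ W_e \subset E_{p_e} \oplus E_{q_e}, \qquad \dim W_e = r + k_e. \]
Its \emph{associated sheaf}
\[ F = \ker\Big(\nu_*E \to \bigoplus_e (E_{p_e} \oplus E_{q_e})/W_e\Big) \]
is torsion-free of rank $r$ and degree $d$. The stack $\fG_{r,d,k}$ of these objects is a $\prod_e \Gr(r+k_e,2r)$-bundle over a stack of vector bundles on $\widetilde{X}$. So it is empty unless all $|k_e| \leq r$, and otherwise it is smooth and irreducible with
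\begin{equation}\label{eqn:dimG}
\dim \fG_{r,d,k} = (g-1)r^2 - \nn{k}.
\end{equation}
Let $G_k$ be the fiber product of $\fG_{r,d,k}$ and $P_X$ over the stack of torsion-free sheaves, and let $\varphi_k : G_k \to P_X$ be the projection. Then $G_k \times B\Gm$ is open in a $\PP^{r-1}$-bundle over $\fG_{r,d,k}$. Hence $G_k$ is empty, or smooth and connected of dimension $(g-1)r^2 - \nn{k} + r$.

\begin{lem}\label{lem:semismall}
\leavevmode
\begin{enumerate}
\item The generalized parabolic bundles of class $(r,d,k)$ whose associated sheaf is a given sheaf of type $a$ are parametrized by
\[ \prod_e \ \bigsqcup_{m + n = a_e - k_e} \Gr(m,a_e) \times \Gr(n,a_e). \]
This variety has dimension at most $(\nn{a} - \nn{k})/2$.
\item The morphism $\varphi_k$ is projective, and
\[ (\varphi_k)_*\QQ[\dim G_k] \cong \bigoplus_{c_e \geq |k_e|,\ c_e \equiv k_e \ (\mathrm{mod}\ 2)} \IC_{P^c}. \]
\item Each nonempty $P^c$ is irreducible, and the cohomology sheaves of $\IC_{P^c}$ are constant on every $P^{[a]}$.
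\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta = \sum_e (p_e + q_e)$. A generalized parabolic bundle with associated sheaf $F$ is the same as a bundle $E$ with $\nu_*E(-\Delta) \subset F \subset \nu_*E$, where $\bigoplus_e W_e = F/\nu_*E(-\Delta)$. Let $E_{\min}$ be $\nu^*F$ modulo torsion, and let $E_{\max}$ be the largest bundle with $\nu_*E_{\max}(-\Delta) \subset F$. The condition on $E$ is then $E_{\min} \subset E \subset E_{\max}$. From $F_{x_e} \cong \cO^{r-a_e} \oplus \mathfrak{m}^{\oplus a_e}$, we see that $E_{\max}/E_{\min}$ is a vector space of dimension $a_e$ at each of $p_e$ and $q_e$. If $E/E_{\min}$ has dimensions $m$ and $n$ at these points, then $\dim W_e = r + a_e - m - n$. Together with \eqref{eqn:grass}, this proves (1).

The quotient $F \to \bigoplus_e W_e$ determines $E$, so it defines a monomorphism from $G_k$ to a relative Quot scheme over $P_X$. We check the valuative criterion of properness. Let $F$ be a family over a discrete valuation ring with a generalized parabolic structure on the generic fiber, and let $K \subset F$ be the kernel of the flat limit of the quotient. Then $K$ has depth two at closed points. The action of $\nu_*\cO$ on $K$ is defined away from finitely many closed points, so it extends. Thus $K = \nu_*E(-\Delta)$, where $E$ is reflexive on a regular surface and hence locally free. The inclusion $F \subset \nu_*E$ extends for the same reason. It stays injective on the special fiber, because $F$ is torsion-free there. So $G_k$ is closed in the Quot scheme, and $\varphi_k$ is projective.

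By Proposition \ref{prop:faltings}, $P^{[a]}$ is smooth of dimension $(g-1)r^2 - \nn{a} + r$, and the vector spaces $E_{\max}/E_{\min}$ at $p_e$ and $q_e$ form vector bundles on it. Over $P^{[a]}$, the map $\varphi_k$ is therefore topologically a disjoint union of products of Grassmann bundles. By \eqref{eqn:grass} it is semismall. The stratum $P^{[a]}$ is relevant exactly when $a_e \geq |k_e|$ and $a_e \equiv k_e \pmod 2$ for all $e$. In that case the fiber has a single component of maximal dimension, given by $m=n$ at each node. This proves (2).

Finally, $P^{[c]}$ is the image of an open subset of $G_c$, so it is irreducible. The complex $\IC_{P^c}$ is a summand of $(\varphi_c)_*\QQ[\dim G_c]$, and Grassmann bundles have constant fiber cohomology. This proves (3).
\end{proof}

The same description shows that $U_X(r,d)$ is irreducible, being the image of an open substack of $\fG_{r,d,0}$. It also gives the irreducibility and the codimension of the loci $U_X^c(r,d)$.

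Saturated subsheaves $F' \subset F$ correspond bijectively to subbundles $E' \subset E$. Give $E'$ the subspaces $W'_e = W_e \cap (E'_{p_e} \oplus E'_{q_e})$, and give $E'' = E/E'$ the images $W''_e$ of the $W_e$. By the snake lemma, the associated sheaves are $F'$ and $F/F'$. In this way, a filtration of $F$ with torsion-free quotients induces a filtration of the generalized parabolic bundle, and the classes $(r_i,d_i,k_i)$ of the quotients add up to $(r,d,k)$. Below, $k_i \cdot k_j$ is the dot product in $\ZZ^\delta$.

\begin{lem}\label{lem:ext}
The stack of filtered generalized parabolic bundles with successive quotients of classes $(r_1,d_1,k_1), \ldots, (r_s,d_s,k_s)$ is a tower of vector bundle stacks and affine bundles over $\prod_i \fG_{r_i,d_i,k_i}$. Its relative dimension is
\[ \sum_{i<j}\big((g-1)r_ir_j + r_id_j - r_jd_i - k_i \cdot k_j\big). \]
\end{lem}

\begin{proof}
By induction we may take $s = 2$. Extensions of $E''$ by $E'$ form a vector bundle stack of relative dimension
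\[ -\chi(E'',E') = (h-1)r_1r_2 + r_1\Big(d_2 - \sum_e k_{2,e}\Big) - r_2\Big(d_1 - \sum_e k_{1,e}\Big). \]
Given the extension, the subspaces $W_e$ inducing $W'_e$ and $W''_e$ form a torsor under the space $\Hom(W''_e, (E'_{p_e} \oplus E'_{q_e})/W'_e)$. This has dimension $(r_2 + k_{2,e})(r_1 - k_{1,e})$. Now add these numbers and use $h + \delta = g$.
\end{proof}

\subsection{The generating function}
Let $w$ be the virtual Poincar\'e series on the completed Grothendieck ring of stacks \cite{BD07}. For a smooth stack $\mathfrak{Y}$ of dimension $n$, put $b(\mathfrak{Y}) = z^{2n}w(\mathfrak{Y})(z^{-1})$. This is the Poincar\'e polynomial if $\mathfrak{Y}$ is a smooth projective variety. It is multiplicative in products and Grassmann bundles, and is unchanged by affine bundles and vector bundle stacks. In a stratification, a stratum of codimension $m$ contributes $z^{2m}$ times its own series. By \cite{AB83, BD07}, the stack of bundles of rank $r$ and any fixed degree on $\widetilde{X}$ has
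\[ b = \frac{\prod_{j=1}^r(1+z^{2j-1})^{2h}}{(1-z^{2r})\prod_{j=1}^{r-1}(1-z^{2j})^2}. \]
Let $\fG^{ss}_{r,d,k} \subset \fG_{r,d,k}$ be the open substack where the associated sheaf is semistable, and write $y^k = \prod_e y_e^{k_e}$.

\begin{prop}\label{prop:count}
We have
\[ \sum_k y^kz^{\nn{k}}\,b(\fG^{ss}_{r,d,k}) = \sA_{r,d} \qquad\text{and}\qquad \sum_k z^{\nn{k}}\,b(G_k) = b(P_C). \]
\end{prop}

\begin{proof}
The finite form of the Jacobi triple product identity is
\[ \sum_{k=-r}^r y^kz^{k^2}\,b(\Gr(r+k,2r)) = \prod_{j=1}^r(1+yz^{2j-1})(1+y^{-1}z^{2j-1}). \]
Applying it at each node gives $\sum_k y^kz^{\nn{k}}b(\fG_{r,d,k}) = \sA_r$.

Stratify $\fG_{r,d,k}$ by the classes $(r_i,d_i,k_i)$ in the filtration induced by the Harder--Narasimhan filtration of $F$. By \eqref{eqn:dimG} and Lemma \ref{lem:ext}, such a stratum has codimension
\[ \sum_{i<j}\big((g-1)r_ir_j + r_jd_i - r_id_j - k_i \cdot k_j\big). \]
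Since $\nn{k} = \sum_i \nn{k_i} + 2\sum_{i<j}k_i \cdot k_j$, the weight $z^{\nn{k}}$ cancels the terms $k_i \cdot k_j$. So if $\sA'_{r,d}$ denotes the first sum in the statement, then
\[ \sA_r = \sum_{d_1/r_1 > \cdots > d_s/r_s} z^{2\sum_{i<j}((g-1)r_ir_j + r_jd_i - r_id_j)}\prod_i \sA'_{r_i,d_i}, \]
where $\sum_i (r_i,d_i) = (r,d)$. This is the Harder--Narasimhan recursion in genus $g$. Zagier \cite{Zag96} solved it for an arbitrary sequence of power series $\sA_r$, and the solution is \eqref{eqn:Ard}. Hence $\sA'_{r,d} = \sA_{r,d}$.

Now put $\sP_{r,d} = \sum_k y^kz^{\nn{k}}b(G_k \times B\Gm)$. Consider the bundle of lines $\ell \subset F_\sigma$ over $\fG^{ss}_{r,d,k}$. Semistable sheaves of a fixed slope form an abelian category on which $F \mapsto F_\sigma$ is exact. So there is a unique smallest subobject $F' \subset F$ with $\ell \subset F'_\sigma$, and $(F',\ell)$ is a framed sheaf. We stratify by the classes $(r',d',k')$ and $(r'',d'',k'')$ of the induced subobject and quotient. By Lemma \ref{lem:ext}, the codimension is $(g-1)r'r'' - k' \cdot k'' + r''$. The terms $k' \cdot k''$ cancel as before. With $\sA_{0,0} = 1$, we obtain
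\[ \frac{1-z^{2r}}{1-z^2}\,\sA_{r,d} = \sum_{\substack{r' + r'' = r,\ r' \geq 1 \\ d'/r' = d/r}} z^{2r''((g-1)r'+1)}\,\sP_{r',d'}\,\sA_{r'',d-d'}. \]
This determines $\sP_{r,d}$ by induction on $r$. At $y_1 = \cdots = y_\delta = 1$, the series $\sA_r$ depends on $g$ but not on $\delta$, so the same is true of $\sP_{r,d}$. Comparing with the case $\delta = 0$ gives the second identity.
\end{proof}

\subsection{A dimension estimate}
Let $f_k = \rho \circ \varphi_k : G_k \to U_X(r,d)$.

\begin{lem}\label{lem:small}
No composition factor of $\pH^{r-1}\big((f_k)_*\QQ[\dim G_k]\big)$ is supported in the strictly semistable locus.
\end{lem}

\begin{proof}
Suppose that a factor is supported on an irreducible subvariety $Y$ of that locus. Let $x = [F_1 \oplus \cdots \oplus F_s]$ be a general point of $Y$, where $s \geq 2$ and $F_i$ is stable of rank $r_i$ and type $a_i$. By the decomposition theorem, $f_k^{-1}(x)$ has nonzero cohomology in degree $\dim G_k + r - 1 - \dim Y$. Hence
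\begin{equation}\label{eqn:lower}
2\dim f_k^{-1}(x) + \dim Y \geq \dim G_k + r - 1.
\end{equation}

At any point of $f_k^{-1}(x)$, a Jordan--H\"older filtration of $F$ induces a filtration of the generalized parabolic bundle. Its quotients have associated sheaves $F_i$, in some order, and classes $(r_i,d_i,k_i)$ with $\sum_i k_i = k$. There are finitely many choices for the order and the $k_i$. By Lemma \ref{lem:semismall}(1), the $i$th quotient moves in a stack of dimension at most $(\nn{a_i} - \nn{k_i})/2 - 1$. The extensions are counted by Lemma \ref{lem:ext}, with all slopes equal. The line $\ell$ adds $r-1$ to the dimension, and removing the scalar automorphisms adds $1$. So for some choice of the $k_i$,
\begin{align*}
2\dim f_k^{-1}(x) &\leq 2r + \sum_i\big(\nn{a_i} - \nn{k_i} - 2\big) + 2\sum_{i<j}\big((g-1)r_ir_j - k_i \cdot k_j\big) \\
&= \dim G_k + r - 2s - \sum_i\big((g-1)r_i^2 - \nn{a_i}\big).
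\end{align*}
On the other hand, $\dim Y \leq \sum_i((g-1)r_i^2 - \nn{a_i} + 1)$. The left side of \eqref{eqn:lower} is therefore at most $\dim G_k + r - s$, which is impossible for $s \geq 2$.
\end{proof}

\section{Proofs of the main results}

Choose a versal family with $\cX_b = X$ and $\dim B = \delta$, so that $t_1, \ldots, t_\delta$ are coordinates at $b$. Let $C$ be a smooth fiber near $X$. The iterated nearby cycle functor
\[ \psi := \psi_{t_1} \circ \cdots \circ \psi_{t_\delta} \]
is exact for the perverse t-structure, and it commutes with proper direct images and smooth pullbacks. It carries $\delta$ commuting monodromy automorphisms. Put
\[ \Psi_P := \psi\,\IC_P, \qquad \Psi_M := \psi\,\IC_M. \]
These are perverse sheaves on $P_X$ and $U_X(r,d)$. By Proposition \ref{prop:faltings},
\begin{equation}\label{eqn:product}
\Psi_P \cong \Psi_{a_1} \boxtimes \cdots \boxtimes \Psi_{a_\delta} \boxtimes \QQ[n]
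\end{equation}
near a point of type $a$. So the monodromies of $\Psi_P$ are unipotent. By \eqref{eqn:summand}, those of $\Psi_M$ are unipotent too. We write $N_e$ for their logarithms. Since $P$ and $M$ are proper over $B$, we have
\begin{equation}\label{eqn:limit}
H^j(P_X,\Psi_P) \cong H^{j + \dim P_C}(P_C), \qquad H^j(U_X(r,d),\Psi_M) \cong \IH^{j+D}(U_C(r,d)).
\end{equation}
Under these isomorphisms, $\exp N_e$ is the monodromy around $t_e = 0$.

\subsection{The nearby cycles}

\begin{prop}\label{prop:P}
We have $\Pi_c(\Psi_P) \cong \IC_{P^c}$ for all $c$, and $\Psi_P$ is tight.
\end{prop}

\begin{proof}
By \eqref{eqn:product}, Lemma \ref{lem:filtration} and Proposition \ref{prop:local}, the sheaf $\Pi_c(\Psi_P)$ is locally isomorphic to $\IC_{P^c}$. So it is the intermediate extension of a local system $\mathcal{L}_c$ of rank one on $P^{[c]}$. We show by induction on $c$ that $\mathcal{L}_c$ is trivial. This is clear for $c = 0$, since $P \to B$ is smooth along $P^{[0]}$.

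Let $c \neq 0$, and suppose that $P^{[c]}$ is nonempty, of dimension $m$. Restrict the filtration of Lemma \ref{lem:filtration} to $P^{[c]}$, and consider the spectral sequence converging to the cohomology sheaves of $\Psi_P|_{P^{[c]}}$. Only the quotients $\Pi_{c'}(\Psi_P)$ with $c' \leq c$ contribute. For $c' < c$ they equal $\IC_{P^{c'}}$ by induction. They contribute constant local systems, by Lemma \ref{lem:semismall}(3), and only in degrees less than $-m$. For $c' = c$ we get $\dim V_c \geq 2$ copies of $\mathcal{L}_c$, all in degree $-m$.

By Proposition \ref{prop:local}(1), the abutment in degree $-m$ is the top cohomology of $\prod_e \GL_{c_e}$, which has rank one. Hence some copy of $\mathcal{L}_c$ is the image of a differential. So $\mathcal{L}_c$ is a subquotient of a constant local system, and is trivial.

The composition factors of $\Psi_P$ are therefore the $\IC_{P^c}$, with multiplicities $\dim V_c$. For each $c$, exactly $\dim V_c$ tuples $k$ satisfy $|k_e| \leq c_e$ and $k_e \equiv c_e \pmod 2$ for all $e$. By Lemma \ref{lem:semismall}(2) and Proposition \ref{prop:count} at $z=1$,
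\[ \tau(\Psi_P) = \sum_c \dim V_c \cdot \dim \IH^*(P^c) = \sum_k \dim H^*(G_k) = \dim H^*(P_C). \]
By \eqref{eqn:limit}, this says that $\Psi_P$ is tight.
\end{proof}

\begin{prop}\label{prop:M}
We have $\Pi_c(\Psi_M) \cong \IC_{U_X^c(r,d)}$ for all $c$, and $\Psi_M$ is tight.
\end{prop}

\begin{proof}
By \eqref{eqn:summand}, $\Psi_M[1-r]$ is a direct summand of $\rho_*\Psi_P$. So $\Psi_M$ is tight, by Proposition \ref{prop:P} and Lemma \ref{lem:tight}(2).

Each composition factor of $\Psi_M$ is a composition factor of $\pH^{r-1}(\rho_*\IC_{P^{c'}})$ for some $c'$. This sheaf is a summand of $\pH^{r-1}((f_{c'})_*\QQ[\dim G_{c'}])$, by Lemma \ref{lem:semismall}(2). By Lemma \ref{lem:small}, no composition factor of $\Psi_M$ is supported in the strictly semistable locus.

Over the stable locus, $\rho$ is smooth with connected fibers. There the functor $\rho^*[r-1]$ is exact and fully faithful on perverse sheaves, and it takes $\Psi_M$ to $\Psi_P$. So Proposition \ref{prop:P} identifies $\Pi_c(\Psi_M)$ with $\IC_{U_X^c(r,d)}$ on the stable locus, where it is simple or zero. As there are no other composition factors, the two sheaves agree everywhere.
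\end{proof}

We can now prove the first theorem.

\begin{mainthm}{1}
For all $r$, $d$, $c$ and $j$,
\[ \IH^j(U_X^c(r,d)) \cong \Hom_{\SL_2^\delta}\big(V_c,\ \IH^{j + \nn{c}}(U_C(r,d))\big). \]
In particular, $\IH^*(U_X(r,d)) \cong \IH^*(U_C(r,d))^{\SL_2^\delta}$.
\end{mainthm}

\begin{proof}
Combine Proposition \ref{prop:M}, Lemma \ref{lem:tight}(1) and \eqref{eqn:limit}. Since $U_X^c(r,d)$ is empty or has dimension $D - \nn{c}$, we get
\[ \IH^j(U_X^c(r,d)) \cong \Pi_c\big(\IH^{j+\nn{c}}(U_C(r,d))\big). \]
The curve $X$ is irreducible, so its $\delta$ vanishing cycles are disjoint and linearly independent in $H_1(C,\QQ)$. They extend to a symplectic basis, in which the $e$th Dehn twist is a nontrivial unipotent element of the $e$th factor of $\SL_2^\delta \subset \Sp_{2g}$. By Lemma \ref{lem:Sp}, $N_e$ is the action of its logarithm. Now apply \eqref{eqn:PiHom}.

Taking $c = 0$ and $j = 0$ shows that stable vector bundles exist on $X$. As $U_X(r,d)$ is irreducible, it equals $U_X^0(r,d)$.
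\end{proof}

\begin{maincor}{2}
The polynomial $z^{\nn{c}}\IP(U_X^c(r,d))$ is the coefficient of $y_1^{c_1}\cdots y_\delta^{c_\delta}$ in $\sI_{r,d}\cdot\prod_e (1 - y_e^{-2})$.
\end{maincor}

\begin{proof}
The multiplicity of $V_c$ in a character of $\SL_2^\delta$ is the coefficient of $y^c$ in its product with $\prod_e(1-y_e^{-2})$. So we must show that
\begin{equation}\label{eqn:char}
\sI_{r,d} = \sum_c z^{\nn{c}}\,\IP(U_X^c(r,d))\operatorname{ch}V_c.
\end{equation}
Lemma \ref{lem:semismall}(2) gives
\[ \sum_k y^kz^{\nn{k}}b(G_k) = \sum_c z^{\nn{c}}\IP(P^c)\operatorname{ch}V_c. \]
If $\gcd(r,d) = 1$, then $P^c$ is a projective bundle over $U_X^c(r,d)$, and $G_k \times B\Gm$ is a projective bundle over $\fG^{ss}_{r,d,k}$. Dividing by $b(\PP^{r-1})$ and using Proposition \ref{prop:count}, we obtain \eqref{eqn:char}.

In general, Theorem \ref{thm:main} says that the right side of \eqref{eqn:char} is the graded character of $\IH^*(U_C(r,d))$. We compute it with the theorem of Mozgovoy--Reineke \cite[\S1]{MR15}. Let $\mathfrak{M}_{r,d}$ be the stack of semistable bundles on $C$. Pushed forward to a point, their theorem states that
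\[ 1 + \sum_{d/r=\mu}\LL^{(1-g)r^2/2}[\mathfrak{M}_{r,d}]\,T^r = \Exp\Big(\sum_{d/r=\mu}\frac{\LL^{-((g-1)r^2+1)/2}\,[\IH^*(U_C(r,d))]}{\LL^{1/2} - \LL^{-1/2}}\,T^r\Big). \]
This holds in the Grothendieck $\lambda$-ring of mixed Hodge structures, with a line element $-\LL^{1/2}$ adjoined and the elements $1 - \LL^n$ inverted.

Take $C$ very general. The Mumford--Tate group of $H^1(C)$ is then $\mathrm{GSp}_{2g}$, so the representation ring of this group embeds in the Grothendieck ring as a $\lambda$-subring. By Lemma \ref{lem:Sp}, $\IH^j(U_C(r,d))$ is the Hodge structure of a representation whose restriction to $\Sp_{2g}$ is the monodromy representation. The class $[\mathfrak{M}_{r,d}]$ is expressed through $H^1(C)$ and $\LL$ by the Harder--Narasimhan recursion and the motivic form of the Atiyah--Bott formula \cite{BD07}.

We may therefore take characters. Send a representation of weight $n$ to $(-z)^{-n}$ times its $\SL_2^\delta$-character, and send $\LL^{1/2}$ to $z^{-1}$. Then $[\mathfrak{M}_{r,d}]$ goes to $z^{-2(g-1)r^2}\sA_{r,d}$. By Poincar\'e duality, $[\IH^*(U_C(r,d))]$ goes to $z^{-2D}$ times its graded character. The identity becomes \eqref{eqn:Ird}, with this graded character in place of $\sI_{r,d}$.
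\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ranktwo}]
Put $J_i = (1+z^i)^{2h}\prod_e\big(1 + z^{2i} + z^i(y_e + y_e^{-1})\big)$. For odd $d$, equation \eqref{eqn:Ard} gives
\[ \sI_{2,d} = \frac{J_1J_3 - z^{2g}J_1^2}{(1-z^2)(1-z^4)}. \]
On taking invariants, each node contributes $(1+z^2)(1+z^6) + z^4$ to $J_1J_3$, and $(1+z^2)^2 + z^2$ to $J_1^2$.
\end{proof}

\subsection{The support theorem}
We return to a base $B$ of any dimension.

\begin{mainthm}{3}
For a versal family, and for all $r$ and $d$,
\[ R\pi_*\IC_M \cong \bigoplus_j \IC_B(L^j)[D - j]. \]
\end{mainthm}

\begin{proof}
By the decomposition theorem, we must show that all simple summands have support $B$. This can be checked \'etale locally, so we may assume that there is a section. Let $f = \pi \circ \rho$. By \eqref{eqn:summand}, it is enough to treat $f_*\IC_P$. Let $R^j$ be the local system on $B^\circ$ with fibers $H^j(P_C)$. Then
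\[ f_*\IC_P \cong \bigoplus_j \IC_B(R^j)[\dim P_C - j] \ \oplus\ K, \]
with $K$ supported on $B \smallsetminus B^\circ$. Fix a point $b \in B \smallsetminus B^\circ$, and put $X = \cX_b$. We show that $K_b = 0$.

The lowest stalk cohomology group of $\IC_B(R^j)$ at $b$ is the space of invariants of the local monodromy, namely $K_0(H^j(P_C)) = \bigcap_e \ker N_e$. Hence
\begin{equation}\label{eqn:stalk}
\dim H^*(P_X, \IC_P|_{P_X}) \geq \dim K_0(H^*(P_C)) + \dim H^*(K_b).
\end{equation}

To compute the left side, cut $B$ down to a slice through $b$ with coordinates $t_1, \ldots, t_\delta$. By Proposition \ref{prop:faltings}, this changes $\IC_P|_{P_X}$ only by a shift. On the slice, the specialization maps for the $t_e$ compose to a morphism
\[ \IC_P|_{P_X}[-\delta] \to \Psi_P. \]
Locally it is the external product of the maps in Proposition \ref{prop:local}(3), so it is an isomorphism onto $K_0(\Psi_P)$. Since $\Psi_P$ is tight, Lemma \ref{lem:tight}(1) and \eqref{eqn:limit} show that the left side of \eqref{eqn:stalk} equals $\dim K_0(H^*(P_C))$. Therefore $K_b = 0$.
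\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{cccl}
\toprule
$g = \delta$ & $r$ & $d$ & $\dim \IH^0,\ \dim \IH^2,\ \ldots,\ \dim \IH^{2D}$ \\
\midrule
2 & 2 & 0 & $1, 3, 4, 4, 3, 1$ \\
2 & 2 & 1 & $1, 3, 6, 6, 3, 1$ \\
2 & 3 & 1 & $1, 3, 8, 18, 30, 36, 30, 18, 8, 3, 1$ \\
3 & 2 & 0 & $1, 4, 10, 18, 23, 23, 18, 10, 4, 1$ \\
3 & 2 & 1 & $1, 4, 11, 23, 36, 36, 23, 11, 4, 1$ \\
\bottomrule
\end{tabular}
\medskip
\caption{Intersection Betti numbers of $U_X(r,d)$ for rational nodal curves. The odd ones vanish.}
\label{table:values}
\end{table}

\end{document}
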